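\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
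\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\St}{St}

\title[Abelian varieties with prescribed reduction]{Cross-ratios and the existence of Abelian varieties with two bad primes and prescribed reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ and $\ell$ be distinct primes. We show that every Abelian variety over a finite field of characteristic $p$ is an isogeny factor of the reduction at $p$ of an Abelian variety over $\Q$ which has good reduction outside $p$ and $\ell$.

We deduce this from a solution, in all dimensions, of Greenberg's problem on decomposition groups for the schemes $M_{0,n}$ over $\Z[1/p\ell]$: the fundamental group of any connected $p$-adic affinoid domain injects into the fundamental group of the scheme. The case of dimension zero is the theorem of Chenevier and Clozel.
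\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Consider an Abelian variety $J$ over $\Q$ and a prime number $p$. The identity component of the fibre at $p$ of its N\'eron model has a largest Abelian quotient $J_p$. This is an Abelian variety over $\F_p$, and its isogeny class is given by a list of Weil numbers \cite{Tate66, Tate69}. Any Weil number occurs for some $J$, as one sees by lifting and restricting scalars, but the primes of bad reduction of $J$ then depend on the Weil number. Fix instead a finite set $S$ of primes, and require $J$ to have good reduction outside $S$. By Faltings \cite{Faltings} there are only finitely many such $J$ of each dimension, so one cannot move $J$ in a family to adjust its reduction. Which isogeny classes occur in $J_p$ as the dimension grows?

The corresponding problem for number fields is a question of Greenberg. Let $\Q_S$ be the maximal extension of $\Q$ unramified outside $S$ and $\infty$, and let $p \in S$. The question is whether the map
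\begin{equation}\tag{1}\label{eqn:intro_fields}
\Gal(\Qpb/\Qp) \longrightarrow \Gal(\Q_S/\Q)
\end{equation}
is injective. Chenevier \cite{Chenevier} obtained the first cases, and Chenevier and Clozel \cite{CC} proved with the twisted trace formula that \eqref{eqn:intro_fields} is injective whenever $|S| \geq 2$. In the introduction of \cite{Chenevier}, Chenevier also raises the question of motives with prescribed reduction. He points out that the automorphic method controls the action of inertia, but gives little control over the Weil numbers.

In this article we prescribe the Weil numbers as well. Let $S = \{p, \ell\}$ be any set of two primes. We prove that \emph{every Abelian variety over a finite field $\F_q$ of characteristic $p$ is an isogeny factor of $J_p \otimes \F_q$ for some $J/\Q$ with good reduction outside $S$} (Theorem~\ref{thm:weil}). More generally, the prime-to-$p$ Tate module of any Abelian variety over a $p$-adic field is a direct summand of that of such a $J$ (Theorem~\ref{thm:tate}).

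These statements follow from a higher-dimensional form of Greenberg's problem. Write $X_d = M_{0,d+3}$ for the moduli scheme over $\Z$ of $d+3$ distinct points on the projective line. Our main result (Theorem~\ref{thm:main}) implies that \emph{for every connected affinoid domain $W$ of the $p$-adic analytic space attached to $X_d$, the map}
\begin{equation}\tag{2}\label{eqn:intro_main}
\pi_1(W) \longrightarrow \pi_1\big(X_d \otimes \Z[1/p\ell]\big)
\end{equation}
\emph{is injective}. For $d = 0$ this is the theorem of Chenevier and Clozel, for which we get a proof without automorphic forms. For $d = 1$ it says, for example, that every finite \'etale cover of a closed $p$-adic disc avoiding $0$, $1$, $\infty$ is split by a Belyi cover with good reduction outside $p$ and $\ell$. The same injectivity holds for a dense open subscheme of any integral scheme of finite type over $\Z$ of characteristic zero (Corollary~\ref{cor:schemes}). To our knowledge, the statement on Abelian varieties was not known for any finite set $S$, and neither was the injectivity of \eqref{eqn:intro_main} for $d \geq 1$ with any finite set of primes inverted.

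Let us say what we do not prove. We realize a given Abelian variety only as a factor, and we do not control the other factors. The variety $J$ is allowed to have bad reduction at $p$. We also need the second prime $\ell$, and we make no claim about $S = \{p\}$.

Apart from \cite{Chenevier, CC}, the closest earlier work is on the resolution of nonsingularities, by Tamagawa \cite{Tamagawa}, Lepage \cite{Lepage} and Mochizuki--Tsujimura \cite{MT}. These authors construct \'etale covers of a $p$-adic curve whose stable reduction has new components above a prescribed place. Here we must also make the new component dominate a prescribed curve, while keeping good reduction at all primes but two. Covers of $p$-adic curves with another kind of prescribed local behaviour are constructed in the recent preprint \cite{OpenAI}.

The text has four chapters. In Chapter 1 we construct Kummer covers of $\PP^1 - \{0,1,\infty\}$ which carry a cohomology class concentrated above a very small disc. This is the local ingredient. It is a variant of computations of Coleman--McCallum \cite{CM} and Lepage \cite{Lepage}.

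In Chapter 2 we rewrite an arbitrary finite \'etale cover of an affinoid as a system of equations between cross-ratios. The method goes back to von Staudt, and is familiar from Mn\"ev's universality theorem \cite{Mnev}.

In Chapter 3 we prove the injectivity of \eqref{eqn:intro_main}, and in Chapter 4 we apply it to curves and Abelian varieties. The appendix contains two approximation lemmas.

Here is the idea of the proof for $d = 0$. Let $K$ be a finite extension of $\Qp$. We find a complement of diagonals $Z \subset \A^m_\Z$, a map
$$
u = (u_1, \ldots, u_m) \colon Z \longrightarrow (\PP^1 - \{0,1,\infty\})^m
$$
given by cross-ratios, and a rational point $c$ of the target, such that $u^{-1}(c)$ has an isolated $p$-adic point with residue field $K$. The number field defined by this fibre ramifies at primes over which we have no control, so we do not use it. Instead, we replace each equation $u_k = c_k$ by a cohomology class on a Kummer cover of degree a power of $p$, concentrated where $u_k$ is $p$-adically close to $c_k$. The constants $c_k$ now enter only through the exponents of the Kummer covers, and so they create no bad primes. The resulting cover $Y \to Z$ is \'etale over $\Z[1/p]$, and its cohomology modulo $\ell$ is unramified outside $p\ell$. On the other hand, the product of our classes breaks up into one class for each solution of $u = c$. These classes have disjoint supports, and so an element of $\Gal(\Qpb/\Qp)$ which acts trivially on the cohomology of $Y$ cannot permute the solutions. For $d > 0$ we carry out the same argument over the base $W$.

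\bigskip

Conventions: The primes $p \neq \ell$ are fixed, $S = \{p,\ell\}$ and $R = \Z[1/p\ell]$. We fix embeddings $\overline{\Q} \subset \Qpb \subset \Cp$, and $|\cdot|$ is the $p$-adic absolute value. Analytic spaces are those of Berkovich, and affinoids are strictly $\Qp$-affinoid unless another base field is mentioned. For a scheme $X$ over $\Z$, $\Z[1/p]$, $R$ or $\Q$, we write $X^\an$ for the analytic space of $X \otimes \Qp$. Cohomology is \'etale cohomology, with coefficients in $\F_\ell$ if none are shown. We put
$$
X_d = \Spec \Z\Big[t_1, \ldots, t_d, \ \prod_i \frac{1}{t_i(t_i - 1)} \prod_{i<j} \frac{1}{t_i - t_j}\Big], \qquad U = X_1 = \PP^1_\Z - \{0,1,\infty\}.
$$

\section{Localized classes}

We construct covers of $U$ with cohomology concentrated near a given point.

\subsection{Essential classes}
We use the following results of Berkovich \cite{Berkovich}. Recall that $\ell \neq p$.
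\begin{itemize}
\item[(\textbf{B1})] For a separated morphism $f$ of schemes of finite type over $\Qp$ or $\Cp$, the sheaves $R^if_!\F_\ell$ commute with analytification \cite[\S 7.1]{Berkovich}.
\item[(\textbf{B2})] For a separated morphism $f$ of analytic spaces, the sheaves $R^if_!\F_\ell$ commute with base change. Their stalks are the compactly supported cohomology groups of the geometric fibres \cite[\S\S 5.3, 7.7]{Berkovich}.
\item[(\textbf{B3})] A closed disc over $\Cp$ has $H^1 = 0$ \cite[\S 6.4]{Berkovich}.
\item[(\textbf{B4})] Let $\xi$ be a point of an analytic space over $\Qp$, with completed residue field $\cH(\xi)$. Every finite extension of $\cH(\xi)$ is the fibre at $\xi$ of a finite \'etale cover of an open neighbourhood of $\xi$ \cite[\S 3.4]{Berkovich}.
\end{itemize}

\begin{definition}
Let $T$ be a separated analytic space over $\Cp$. A class in $H^m_c(T)$ is \emph{essential} if its image in $H^m(T)$ is non-zero.
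\end{definition}

Let $T'$ and $T''$ be open subsets of $T$, and consider the composition
\begin{equation}\label{eqn:composition}
H^m_c(T') \longrightarrow H^m_c(T) \longrightarrow H^m(T) \longrightarrow H^m(T'').
\end{equation}
If $T' = T''$, this is the natural map which forgets supports. If $T'$ and $T''$ are disjoint, it is zero. In particular, an essential class of $T'$ remains essential in $T$. This way of passing from an open subset to the whole space is also used in the study of Lubin--Tate spaces, cf.\ \cite{Mieda}.

\subsection{A model curve}
Put $n = 2$ if $p$ is odd and $n = 3$ if $p = 2$, so that $n$ is prime to $p$. Put $\rho = |p|^{1/(p-1)}$. Let $E$ be the smooth projective curve over $\Cp$ with affine equation $y^p = 1 + w^n$. Its genus is $(p-1)(n-1)/2 > 0$. Let $T_0$ be the open subset of its analytic space defined by $|w|^n < \rho$.

\begin{lemma}\label{lem:model}
For every $m \geq 1$ there is an essential class in $H^m_c(T_0^m)$.
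\end{lemma}
\begin{proof}
We have $w^n = \prod_\zeta (y - \zeta)$, where $\zeta$ ranges over the $p$-th roots of unity, and $|\zeta - 1| \leq \rho < \rho^{1/p}$. Thus $T_0$ is also defined by $|y - 1| < \rho^{1/p}$. Its complement is the inverse image of the closed disc $|y-1| \geq \rho^{1/p}$ around $y = \infty$. On this disc we have
$$
w^n = (y-1)^p \prod_\zeta \Big(1 + \frac{1 - \zeta}{y - 1}\Big),
$$
and the product is the $n$-th power of a unit, because $n$ is prime to $p$. For the same reason, the complement of $T_0$ is then the cover of this disc obtained by extracting an $n$-th root of its coordinate $(y-1)^{-1}$. So it is again a closed disc. By (B1), (B3) and excision, the map $H^1_c(T_0) \to H^1(E)$ is surjective.

By Poincar\'e duality on $E$ we can therefore find $\alpha_0, \beta_0 \in H^1_c(T_0)$ whose cup product has non-zero image in $H^2(E)$. Let $\alpha, \beta \in H^m_c(T_0^m)$ be their $m$-fold exterior products. By the K\"unneth formula, $\alpha \cup \beta$ has non-zero image in $H^{2m}(E^m)$. The class $\alpha \cup \beta \in H^{2m}_c(T_0^m)$ depends on $\alpha$ only through its image in $H^m(T_0^m)$. Hence this image is non-zero.
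\end{proof}

\subsection{Kummer covers near a critical point}

\begin{definition}
We write $\Sigma$ for the set of $c \in \Q - \{0,1\}$ such that $c$ or $1-c$ is a square in $\Q$.
\end{definition}

The restriction to $\Sigma$ is only needed when $p = 2$.

\begin{proposition}\label{prop:kummer}
Let $c \in \Sigma$, and let $D \subset U^\an$ be an open disc with centre $c$. There is a finite \'etale cover $C \to U \otimes \Z[1/p]$ such that the inverse image of $D_{\Cp}$ in $C^\an_{\Cp}$ contains an open subset isomorphic to $T_0$.
\end{proposition}
\begin{proof}
Using the automorphism $x \mapsto 1-x$ of $U$, we may assume that $c$ is a square. We first define a finite \'etale cover $U' \to U \otimes \Z[1/p]$, a rational point $\gamma$ of $U'$ above $c$, and a differential $\omega$.
\begin{itemize}
\item If $p$ is odd, then $U' = U \otimes \Z[1/p]$, $\gamma = c$, and $\omega = \dfrac{(x - \gamma)\,dx}{x(x-1)}$.
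\item If $p = 2$, then $U' = \PP^1_{\Z[1/2]} - \{0, \pm 1, \infty\}$, mapping to $U$ by $x \mapsto x^2$. We take $\gamma \in \Q$ with $\gamma^2 = c$, and $\omega = \dfrac{(x - \gamma)^2\,dx}{x(x^2-1)}$.
\end{itemize}
In both cases $\omega$ is a rational linear combination of the forms $dx/(x-b)$, where $b$ ranges over the finite punctures of $U'$. So a non-zero integer multiple of $\omega$ equals $df/f$ for a unit $f = \prod_b (x-b)^{a_b}$ on $U'$. We take for $C$ the cover
$$
y^{p^k} = f(x)
$$
of $U'$. It is finite \'etale over $U \otimes \Z[1/p]$. We show that it has the required property if $k$ is large.

We work over $\Cp$. The form $\omega$ vanishes to order $n-1$ at $\gamma$, so $\log(f/f(\gamma))$ vanishes there to order $n$. Hence there is an analytic coordinate $s$ which identifies a small open disc around $\gamma$ with a disc $|s| < \varepsilon$, and for which
$$
f = f(\gamma) \exp(s^n).
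$$
We may assume that this disc maps into $D$. Take $k$ so large that $|p|^{k-1}\rho \leq \varepsilon^n$, and put $s = \lambda v$ with $\lambda^n = p^{k-1}$. On the smaller disc $\Delta = \{|v|^n < \rho\}$ the series $\exp(v^n)$ converges, and $f = f(\gamma) \exp(v^n)^{p^{k-1}}$. Divide $y$ by a $p^k$-th root of $f(\gamma)$. The cover over $\Delta$ is then the disjoint union of the covers $y^p = \zeta \exp(v^n)$, where $\zeta^{p^{k-1}} = 1$. We keep the one with $\zeta = 1$.

The function $h = (\exp(v^n) - 1)/v^n$ satisfies $|h - 1| < 1$ on $\Delta$. Since $n$ is prime to $p$, it has an $n$-th root with the same property, and $w = v h^{1/n}$ is an automorphism of $\Delta$. In the coordinate $w$ our cover is $y^p = 1 + w^n$ with $|w|^n < \rho$. This is $T_0$.
\end{proof}

\section{Cross-ratio equations}

We embed a finite \'etale cover of an affinoid, together with a tube around it, in a complement of diagonals.

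\subsection{Complements of diagonals}

\begin{definition}
Let $z_1, \ldots, z_m$ be the coordinates of $\A^m$. A \emph{diagonal} of $X_d \times \A^m$ is one of the hyperplanes
$$
z_i = z_j \ (i \neq j), \qquad z_i = 0, \qquad z_i = 1, \qquad z_i = t_j.
$$
A \emph{complement of diagonals} is an open subscheme $Z \subset X_d \times \A^m$ obtained by removing some of the diagonals. We write $\pi \colon Z \to X_d$ for the projection.
\end{definition}

All our control on the primes outside $S$ comes from the following lemma.

\begin{lemma}\label{lem:lisse}
Let $Z$ be a complement of diagonals, and let $\cF$ be a lisse $\F_\ell$-sheaf on $Z_R$. Then the sheaves $R^i\pi_!\cF$ are lisse on $X_{d,R}$.
\end{lemma}
\begin{proof}
Assume first that all the diagonals have been removed, so that $Z = X_{d+m}$. By the Leray spectral sequence we may assume $m = 1$. Then $Z_R$ is the complement of $d+3$ disjoint sections in the projective line over $X_{d,R}$. The base is regular, its generic point has characteristic zero, and $\ell$ is invertible on it. In this situation every lisse sheaf is tamely ramified along the sections, and its higher direct images with compact support are lisse (\cite[Exp.~XIII]{SGA1}, \cite[\S 4.7]{Katz}).

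In general we use induction on $m$ and on the number of diagonals that have not been removed. Let $H$ be such a diagonal. The differences of the functions $0, 1, t_1, \ldots, t_d$ are units on $X_d$. So any other diagonal meets $H \cong X_d \times \A^{m-1}$ in a diagonal or not at all. The induction hypothesis thus applies both to $Z - H$ and to $Z \cap H$. We conclude by the excision sequence, since kernels, cokernels and extensions of lisse sheaves are lisse.
\end{proof}

We use the cross-ratios
$$
[a, b, e, f] = \frac{(a-e)(b-f)}{(a-f)(b-e)}, \qquad [a,b,e,\infty] = \frac{a-e}{b-e}.
$$
We call a cross-ratio of elements of a ring \emph{regular} if the differences of its finite entries are all units. In that case the cross-ratio $x$ and the element $1-x$ are both units, so $x$ is a point of $U$.

\subsection{Constructible functions}\label{sect:constructible}
In this section $B$ is a non-zero affinoid algebra with a residue norm $\|\cdot\|$. We fix a point $t = (t_1, \ldots, t_d) \in X_d(B)$ and elements $y_1, \ldots, y_r \in B$. Let $\cO$ be the localization of $\Q[T_1, \ldots, T_d, Y_1, \ldots, Y_r]$ at the polynomials whose value at $(t,y)$ is a unit of $B$. An element of $\cO$ is a unit as soon as its value in $B$ is a unit. In particular we have:
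\begin{equation}\label{eqn:large}
\text{if } g \in \cO,\ M \in \Q \text{ and } |M| > \|g(t,y)\|, \text{ then } g + M \in \cO^\times.
\end{equation}

\begin{definition}
A \emph{construction} is a sequence $g_1, \ldots, g_m \in \cO$ with $m \geq r$, such that $g_k = Y_k$ for $k \leq r$, and such that for each $k > r$ there is a regular cross-ratio
\begin{equation}\label{eqn:step}
[g_k, a, b, e] = c_k \in \Sigma,
\end{equation}
where $a, b, e$ are taken from the list $0, 1, T_1, \ldots, T_d, g_1, \ldots, g_{k-1}$, except that $e$ may also be $\infty$. An element of $\cO$ is \emph{constructible} if it is one of $0, 1, T_1, \ldots, T_d$, or if it occurs in a construction.
\end{definition}

Constructions can be concatenated, so finitely many constructible elements can always be obtained from a single construction.

\begin{proposition}\label{prop:staudt}
Every polynomial in $\Q[T, Y]$ is constructible.
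\end{proposition}
\begin{proof}
Taking $e = \infty$ in \eqref{eqn:step} gives the following rule:
\begin{itemize}
\item[($\star$)] if $a$ and $b$ are constructible, $a - b \in \cO^\times$ and $c \in \Sigma$, then $ca + (1-c)b$ is constructible.
\end{itemize}
We also note that every $\lambda \in \Q^\times$ is a product of two elements of $\Sigma$. Indeed,
$$
\lambda = \Big(\frac{\lambda + \mu^2}{2\mu}\Big)^2 \cdot \Big(1 - \Big(\frac{\lambda - \mu^2}{\lambda + \mu^2}\Big)^2\Big),
$$
and both factors lie in $\Sigma$ for all but finitely many $\mu \in \Q^\times$. In the steps below, $g$ and $h$ are constructible, and $M$ is a rational number with $|M|$ large enough for \eqref{eqn:large} to apply.

\emph{Constants.} Write $\lambda = cc'$ with $c, c' \in \Sigma$. Two applications of ($\star$) with $b = 0$ lead from $1$ to $c$ and then to $\lambda$. So all rational numbers are constructible.

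\emph{Affine maps.} Let $\lambda = cc'$ as before, and let $\nu \in \Q$. By ($\star$), the element $g' = cg + (1-c)M$ is constructible. Define $M' \in \Q$ by $c'(1-c)M + (1-c')M' = \nu$. Then
$$
g' - M' = cg + \frac{(1-c)M - \nu}{1-c'}
$$
is a unit. So $c'g' + (1-c')M' = \lambda g + \nu$ is constructible.

\emph{Sums.} Apply ($\star$) with $c = 4$, $a = g/4 + M$ and $b = -h/3$. We get $g + h + 4M$, and hence $g + h$. Thus the constructible elements form a $\Q$-vector space.

\emph{Inverses.} Assume that $g$, $g-1$ and $g-4$ are units. Put $x = (g-1)/3$ and $z = 4x/g$. The elements
$$
x, \qquad x - 1, \qquad z, \qquad z - 1 = (x-1)/g, \qquad z - x = 3x(1-x)/g
$$
are units, and $[z, x, 0, 1] = 4$. So $z = \frac43 - \frac43 g^{-1}$ is constructible, and therefore so is $g^{-1}$.

\emph{Products.} Put $G = g + M$. The previous step applies to $G$ and to $G+1$, so
$$
H = \frac1G - \frac1{G+1} = \frac{1}{G^2 + G}
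$$
is constructible. It is a unit, and its value in $B$ has norm at most $|M|^{-2}$. So $H - 1$ and $H - 4$ are units as well, and $H^{-1} = G^2 + G$ is constructible. It follows that $g^2$ is constructible. Finally we use $2gh = (g+h)^2 - g^2 - h^2$.

The constructible elements thus form a $\Q$-algebra which contains all the variables.
\end{proof}

\subsection{Tubes}

\begin{definition}
Let $W$ be an affinoid with algebra $A$. A morphism $W \to X_d^\an$, given by a point $t \in X_d(A)$, is \emph{unramified} if $dt_1, \ldots, dt_d$ generate the module $\Omega_A$ of continuous differentials of $A$ over $\Qp$.
\end{definition}

\begin{example}
The inclusion of an affinoid domain in $X_d^\an$ is unramified. For $d = 0$ one may take for $A$ any finite extension of $\Qp$. If $W \to X_d^\an$ is unramified and $W' \to W$ is finite \'etale, then $W' \to X_d^\an$ is unramified.
\end{example}

For a scheme $Z$ over $X_d$ we write $Z_W = Z^\an \times_{X_d^\an} W$.

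\begin{proposition}\label{prop:tube}
Let $W$ be a connected affinoid with an unramified morphism to $X_d^\an$, and let $W' \to W$ be a non-empty finite \'etale cover. There exist
\begin{itemize}
\item a complement of diagonals $Z \subset X_d \times \A^m$, with $m \geq 1$;
\item a morphism $u \colon Z \to U^m$ defined over $\Z$;
\item open discs $D_1, \ldots, D_m \subset U^\an$ with centres in $\Sigma$;
\end{itemize}
such that, for $D = D_1 \times \cdots \times D_m$, there is an open immersion
$$
\iota \colon W' \times D \longrightarrow Z_W
$$
of spaces over $W \times (U^m)^\an$.
\end{proposition}
\begin{proof}
Let $A$ and $B$ be the algebras of $W$ and $W'$. Fix a $\Qp$-homomorphism $\bar w \colon A \to \Qpb$, and let $\Phi$ be the finite set of its extensions to $B$. By Lemma~\ref{lem:algebraize} there are $r \geq 1$, elements $y_1, \ldots, y_r \in B$ and polynomials $f_1, \ldots, f_r \in \Q[T,Y]$ such that
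\begin{equation}\label{eqn:system}
f(t,y) = 0, \qquad \det\big(\partial f_i/\partial Y_j\big)(t,y) \in B^\times,
\end{equation}
and such that the elements of $\Phi$ take distinct values on the tuple $y$.

\emph{The equations.} We apply Proposition~\ref{prop:staudt}, and choose a construction $g_1, \ldots, g_m$ in which each polynomial $f_i + 4$ occurs, say as $g_{k(i)}$. (These polynomials involve the variables $Y_j$, so they are not among $0, 1, T_1, \ldots, T_d$.) For $k > r$, let $u_k$ be the cross-ratio \eqref{eqn:step}, with each $g_j$ replaced by the coordinate $z_j$ and each $T_j$ by $t_j$. For $i \leq r$ put
$$
u_i = [z_{k(i)}, 1, 0, \infty] = z_{k(i)}, \qquad c_i = 4.
$$
Let $Z \subset X_d \times \A^m$ be the locus where all of $u_1, \ldots, u_m$ are regular. It is a complement of diagonals, and $u = (u_1, \ldots, u_m)$ is a morphism from $Z$ to $U^m$. Put $s_k = g_k(t,y) \in B$. Then $(t,s)$ is a $B$-valued point of $Z$, and $u(t,s) = c := (c_1, \ldots, c_m)$.

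Let $Z' \subset Z_\Q$ be the open subscheme where $\det(\partial u_k/\partial z_j)$ is invertible. The morphism $(\pi, u) \colon Z' \to (X_d \times U^m)_\Q$ is \'etale. We claim that $(t,s)$ lies in $Z'(B)$. It suffices to check this at each maximal ideal of $B$. For $k > r$, the function $u_k$ does not involve $z_{k+1}, \ldots, z_m$, and $\partial u_k/\partial z_k \neq 0$. So the common kernel of $du_{r+1}, \ldots, du_m$ on the tangent space to the fibre of $\pi$ has dimension $r$. The relations \eqref{eqn:step} hold identically in $Y$, so this kernel is the tangent space to the graph $Y \mapsto (g_k(t,Y))_k$. On this graph $u_i = f_i + 4$ for $i \leq r$. By \eqref{eqn:system}, the forms $du_1, \ldots, du_r$ are independent on its tangent space. This proves the claim.

\emph{The tube.} Write $u_k = P_k/Q_k$, with the numerator and denominator of the cross-ratio. Let $L \in \mathrm{GL}_m(B)$ be the Jacobian matrix of the polynomials $P_k - c_kQ_k$ with respect to $z$ at the point $(t,s)$. For a small $\delta \in |\Qp^\times|$, let $B_\delta$ be the algebra of power series over $B$ which converge on the closed polydisc $|v_k - c_k| \leq \delta$, with its Gauss norm. Consider the system of polynomials over $B_\delta$
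$$
\Psi(H) = L^{-1} \cdot \big(P_k(t, s+H) - v_k Q_k(t, s+H)\big)_{k}.
$$
As $\delta \to 0$, its coefficients remain bounded, while $\Psi(0)$ and $\Psi'(0) - 1$ have norm $O(\delta)$. By Lemma~\ref{lem:hensel} it has a zero $h \in B_\delta^m$ of norm $O(\delta)$. By the uniqueness in that lemma, $h$ vanishes at $v = c$. For $\delta$ small, the finitely many functions that are inverted on $Z'$ remain units at $(t, s+h)$. So $(t,s+h)$ is a point of $Z'(B_\delta)$, and $u(t,s+h) = v$. Let $D_k$ be the open disc of radius $\delta$ around $c_k$. We obtain a morphism
$$
\iota \colon W' \times D \longrightarrow Z'_W \subset Z_W
$$
over $W \times (U^m)^\an$.

\emph{Injectivity.} The spaces $W' \times D$ and $Z'_W$ are \'etale and separated over $W \times (U^m)^\an$. Hence $\iota$ is \'etale, and the locus in $(W' \times_W W') \times D$ where the two pull-backs of $\iota$ agree is open and closed. Remove the diagonal from this locus. What remains is finite \'etale over the connected space $W \times D$. Its fibre at $(\bar w, c)$ is empty, because $s_k = y_k$ for $k \leq r$ and the elements of $\Phi$ take distinct values on $y$. So it is empty. Thus $\iota$ is an \'etale monomorphism, and therefore an open immersion.
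\end{proof}

\section{Fundamental groups}

We combine the classes of Chapter 1 with the tubes of Chapter 2.

\subsection{The separation argument}
For a connected affinoid $W$ with algebra $A$ we write $\pi_1(W) = \pi_1(\Spec A)$. This group classifies the finite \'etale covers of $W$. A morphism $W \to X_d^\an$ gives a morphism of schemes $\Spec A \to X_{d,R}$, and hence a homomorphism of fundamental groups.

\begin{theorem}\label{thm:main}
Let $d \geq 0$, and let $W$ be a connected affinoid with an unramified morphism to $X_d^\an$. Then the homomorphism $\pi_1(W) \to \pi_1(X_{d,R})$ is injective.
\end{theorem}
\begin{remark}
Equivalently, every finite \'etale cover of $W$ is split by the pull-back to $W$ of some connected finite \'etale cover of $X_{d,R}$.
\end{remark}
\begin{proof}
We take as base point a point $\bar w$ of $W$ with values in $\Qpb \subset \Cp$. Let $\sigma \in \pi_1(W, \bar w)$ lie in the kernel. Let $\varphi \colon W' \to W$ be a non-empty finite \'etale cover, and let $\Phi$ be its fibre over $\bar w$. We must show that $\sigma$ acts trivially on $\Phi$.

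Take $Z$, $u$, $D$ and $\iota$ as in Proposition~\ref{prop:tube}. For each $k$, let $C_k \to U \otimes \Z[1/p]$ be a cover given by Proposition~\ref{prop:kummer} for the disc $D_k$. Let $T$ be the inverse image of $D$ in $(C_1 \times \cdots \times C_m)^\an$. Then $T_{\Cp}$ contains an open subset isomorphic to $T_0^m$. By Lemma~\ref{lem:model} and \eqref{eqn:composition}, there is an essential class
$$
\alpha \in H^m_c(T_{\Cp}).
$$

Define
$$
Y = Z_R \times_{U_R^m} (C_1 \times \cdots \times C_m)_R,
$$
and let $\varpi \colon Y \to X_{d,R}$ be the projection. The scheme $Y$ is finite \'etale over $Z_R$. By Lemma~\ref{lem:lisse}, the sheaf
$$
\cG = R^m\varpi_!\F_\ell
$$
is lisse on $X_{d,R}$. Consequently $\sigma$ acts trivially on its stalk $\cG_{\bar w} = H^m_c(Y_{\bar w})$.

The pull-back of $\iota$ to $Y$ is an open immersion $W' \times T \to Y_W$ over $W$. Let $\cM$ be the sheaf on $W'$ obtained by pulling back the discrete $\Gal(\Qpb/\Qp)$-module $H^m_c(T_{\Cp})$. By (B1) and (B2), extension by zero gives a morphism of sheaves on $W$,
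$$
\varphi_*\cM \longrightarrow \cG|_W.
$$
The target is a finite locally constant sheaf, and the source is a union of such sheaves. On the stalks at $\bar w$ we therefore get a $\pi_1(W, \bar w)$-equivariant map
\begin{equation}\label{eqn:theta}
\theta \colon \bigoplus_{x \in \Phi} H^m_c(T_{\Cp}) \longrightarrow H^m_c(Y_{\bar w}).
\end{equation}
On the left hand side, $\sigma$ sends the summand indexed by $x$ to the summand indexed by $\sigma x$. The map $\theta$ is extension by zero from the pairwise disjoint open subsets $T_x = \{x\} \times T_{\Cp}$ of the analytic fibre of $Y_W$ over $\bar w$.

Let $x \in \Phi$, and write $\alpha_x$ for the class $\alpha$ placed in the summand indexed by $x$. As $\sigma$ acts trivially on the right hand side of \eqref{eqn:theta}, we have
$$
\theta(\sigma \alpha_x) = \theta(\alpha_x).
$$
Forget supports and restrict both sides to $H^m(T_x)$. By \eqref{eqn:composition}, the right hand side becomes non-zero, because $\alpha$ is essential. If $\sigma x \neq x$, then the left hand side becomes zero, because $T_{\sigma x}$ is disjoint from $T_x$. Hence $\sigma x = x$, which is what we had to show.
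\end{proof}

\begin{remark}
The cover $Y \to Z$ is already finite \'etale over $\Z[1/p]$, and it does not depend on $\ell$. The prime $\ell$ enters only as the characteristic of the coefficients.
\end{remark}

\subsection{Decomposition groups}

\begin{corollary}\label{cor:points}
For every point $\xi \in X_d^\an$, the absolute Galois group of $\cH(\xi)$ injects into $\pi_1(X_{d,R})$.
\end{corollary}
\begin{proof}
Let $L$ be a finite Galois extension of $\cH(\xi)$. By (B4), it is the fibre of a finite \'etale cover of a connected affinoid neighbourhood $W$ of $\xi$. An element of the kernel has trivial image in $\pi_1(W)$ by Theorem~\ref{thm:main}, and so it acts trivially on $L$.
\end{proof}

For $d = 0$ we recover the theorem of Chenevier and Clozel \cite[Th\'eor\`eme A]{CC}. We use it below in the form
\begin{equation}\label{eqn:dense}
\Qpb = \Qp \cdot \Q_S.
\end{equation}

\begin{corollary}\label{cor:schemes}
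Let $V$ be an integral scheme of finite type over $\Z$ whose function field has characteristic zero. There is a non-empty open subscheme $V' \subset V$, independent of $p$ and $\ell$, such that for every connected affinoid domain $W \subset V'^{\,\an}$ the map $\pi_1(W) \to \pi_1(V' \otimes \Z[1/p\ell])$ is injective.
\end{corollary}
\begin{proof}
Choose a transcendence basis $t_1, \ldots, t_d$ of the function field over $\Q$. On a small enough affine open $V'$ it defines a morphism $V' \to X_d$ which is \'etale over $\Q$. Then $W \to X_d^\an$ is unramified. By Theorem~\ref{thm:main}, the composition $\pi_1(W) \to \pi_1(V'_R) \to \pi_1(X_{d,R})$ is injective.
\end{proof}

\section{Abelian varieties}

We apply Corollary~\ref{cor:points} twice. The case $d = 1$ produces a given Abelian variety over $\Fpb$, and the case $d = 0$ lets us descend to the given base field.

\subsection{Curves}

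\begin{theorem}\label{thm:curves}
Let $\Gamma$ be a smooth projective connected curve of positive genus over $\Fpb$. There exist a number field $F \subset \Q_S$ and a smooth projective curve $\overline Y$ over $\cO_F[1/p\ell]$, with geometrically connected fibres, such that:
\begin{itemize}
\item[(\textit{i})] there is a finite morphism $\overline Y \to \PP^1_{\cO_F[1/p\ell]}$ which is \'etale outside $0$, $1$, $\infty$;
\item[(\textit{ii})] the semistable reduction of $\overline Y \otimes \Qpb$ has a component whose normalization dominates $\Gamma$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose a model $\Gamma_0$ of $\Gamma$ over a finite field, and write its function field $k$ as a finite separable extension of $\F_p(t)$. Let $\xi \in U^\an$ be the Gauss point. The field $\cH(\xi)$ is complete and discretely valued, with residue field $\F_p(t)$. Let $L$ be its unramified extension with residue field $k$. By Corollary~\ref{cor:points} and compactness, there is a connected finite Galois \'etale cover $Y \to U_R$ such that $L$ embeds in $\cH(\eta)$ for a point $\eta \in Y^\an$ above $\xi$.

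Let $\overline Y$ be the normalization of $\PP^1_R$ in $Y$. The branch locus lies in three disjoint sections, whose generic points have characteristic zero. By Abhyankar's lemma \cite[Exp.~XIII, \S 5]{SGA1}, the scheme $\overline Y$ is smooth and projective over $R$. Its Stein factorization is thus finite \'etale over $R$. It has the form $\Spec \cO_F[1/p\ell]$ for a number field $F$ unramified outside $S$. This gives (\textit{i}).

Choose a point $\eta'$ of $Y^\an_{\Cp}$ above $\eta$. The connected component on which it lies determines an embedding $F \to \Qpb$, and we use it to view $F$ as a subfield of $\Q_S$. The residue field of $\cH(\eta')$ is the function field of a smooth projective curve $\Gamma'$ over $\Fpb$, and it contains $k$. So $\Gamma'$ dominates a Frobenius twist of $\Gamma$. As $\Gamma$ is defined over a finite field, this twist dominates $\Gamma$. In particular $\Gamma'$ has positive genus. A point whose residue curve has positive genus corresponds to a component of every semistable model, because the other points lie in open discs and annuli. This gives (\textit{ii}).
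\end{proof}

\subsection{Tate modules}
Let $\lambda \neq p$ be a prime, and write $V_\lambda$ for the rational $\lambda$-adic Tate module. Let $K \subset \Qpb$ be a finite extension of $\Qp$, with absolute Galois group $G_K$. We view the Tate module of an Abelian variety over the residue field of $K$ as an unramified representation of $G_K$. We write $\St$ for the Tate module of a Tate elliptic curve. It is the unique non-split extension of $\Q_\lambda$ by $\Q_\lambda(1)$, up to isomorphism of representations.

Let $A$ be an Abelian variety over $K$. For every large enough finite extension $K'/K$, it has semistable reduction over $K'$ with split toric part. Let $\tau$ be the rank of the toric part, and let $\overline A$ be the Abelian part. Then
\begin{equation}\label{eqn:semistable}
V_\lambda(A)|_{G_{K'}} \cong V_\lambda(\overline A) \oplus \St^{\oplus \tau}.
\end{equation}
Indeed, by \cite[Exp.~IX]{SGA7} the left hand side has a filtration with graded pieces $\Q_\lambda(1)^\tau$, $V_\lambda(\overline A)$ and $\Q_\lambda^\tau$. The monodromy operator kills the first two steps, and maps the last graded piece isomorphically onto the first. The decomposition by the weights of a lift of Frobenius then gives \eqref{eqn:semistable}.

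\begin{theorem}\label{thm:tate}
Let $A$ be an Abelian variety over $K$, or over the residue field of $K$. There is an Abelian variety $J$ over $\Q$, with good reduction outside $p$ and $\ell$, such that $V_\lambda(A)$ is a direct summand of $V_\lambda(J)|_{G_K}$ for every prime $\lambda \neq p$.
\end{theorem}
\begin{proof}
In both cases \eqref{eqn:semistable} holds for some $K'$, $\overline A$ and $\tau$ which do not depend on $\lambda$. In the second case we have $\tau = 0$.

Over $\Fpb$, the variety $\overline A$ is an isogeny factor of the Jacobian of some curve $\Gamma$ of positive genus. Take $F$ and $\overline Y$ as in Theorem~\ref{thm:curves}. The Abelian part of the semistable reduction of a Jacobian is the product of the Jacobians of the normalized components \cite[\S 9.2]{BLR}. So $\overline A$ is, over $\Fpb$, an isogeny factor of the Abelian part of the reduction of $\Jac(\overline Y_F)$.

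For the toric part we use a modular Jacobian $J_0(p\ell^e)$. It has good reduction outside $S$. Its toric rank at $p$ is one less than the number of supersingular points of $X_0(\ell^e)$ in characteristic $p$ \cite{DR}. We take $e$ so large that this rank is positive. Put
$$
J' = \Jac(\overline Y_F) \times J_0(p\ell^e)_F^{\,\tau}.
$$
This Abelian variety over $F$ has good reduction outside $S$. Compare the decompositions \eqref{eqn:semistable} for $A$ and for $J'$. We find a finite extension $K''$ of $K' \cdot F$ over which $V_\lambda(A)$ is a direct summand of $V_\lambda(J')$, for all $\lambda \neq p$.

By \eqref{eqn:dense}, there is a number field $F'$ with $F \subset F' \subset \Q_S$ such that $N = \Qp \cdot F'$ contains $K''$. We take
$$
J = \Res_{F'/\Q}\,(J'_{F'}).
$$
As $F'$ is unramified outside $S$, the variety $J$ has good reduction outside $S$. Its Tate module is induced from that of $J'_{F'}$. By Mackey's formula, $V_\lambda(J)|_{G_K}$ has the direct summand $\Ind_{G_N}^{G_K} V_\lambda(J')$. This in turn has the direct summand
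$$
\Ind_{G_N}^{G_K} \big(V_\lambda(A)|_{G_N}\big) = V_\lambda(A) \otimes \Ind_{G_N}^{G_K} \Q_\lambda,
$$
of which $V_\lambda(A)$ is a direct summand.
\end{proof}

\begin{remark}
By taking products, one can prescribe such a summand at every prime of a finite set of at least two primes, with good reduction outside this set.
\end{remark}

\subsection{Weil numbers}
Recall that $J_p$ denotes the largest Abelian quotient of the identity component of the fibre at $p$ of the N\'eron model of $J$.

\begin{theorem}\label{thm:weil}
Let $A$ be an Abelian variety over a finite field $\F_q$ of characteristic $p$. There is an Abelian variety $J$ over $\Q$, with good reduction outside $p$ and $\ell$, such that $A$ is an isogeny factor of $J_p \otimes \F_q$ over $\F_q$.
\end{theorem}
\begin{proof}
Let $K$ be the unramified extension of $\Qp$ with residue field $\F_q$, and take $J$ as in Theorem~\ref{thm:tate}. The summand $V_\lambda(A)$ lies in the inertia invariants of $V_\lambda(J)$. These invariants form the Tate module of the special fibre of the N\'eron model \cite[Exp.~IX]{SGA7}. They are therefore an extension of $V_\lambda(J_p)$ by the Tate module of a torus. The Frobenius of $\F_q$ has eigenvalues of complex absolute value $q$ on the torus, and $q^{1/2}$ on $V_\lambda(A)$. So $V_\lambda(A)$ injects into $V_\lambda(J_p \otimes \F_q)$. By Tate's theorem \cite[Thm.~1]{Tate66}, this means that $A$ is isogenous over $\F_q$ to an Abelian subvariety of $J_p \otimes \F_q$.
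\end{proof}

\begin{corollary}
Let $\alpha$ be an algebraic integer all of whose complex conjugates have absolute value $\sqrt p$. There is a simple Abelian variety over $\Q$, with good reduction outside $p$ and $\ell$, whose Euler factor at $p$ has $\alpha$ as a reciprocal root.
\end{corollary}
\begin{proof}
By Honda's theorem \cite{Tate69}, the number $\alpha$ is a Frobenius eigenvalue of an Abelian variety over $\F_p$. Theorem~\ref{thm:weil} gives a $J$ whose Euler factor at $p$ has $\alpha$ as a reciprocal root. The same then holds for one of the simple factors of $J$.
\end{proof}

\section{Appendix}

We prove the two approximation lemmas that were used in Proposition~\ref{prop:tube}.

\subsection{Hensel's lemma}
The norm of a vector or a matrix is the maximum of the norms of its entries.

\begin{lemma}\label{lem:hensel}
Let $B$ be a non-Archimedean Banach $\Qp$-algebra. Let $\Psi$ be a system of $r$ polynomials over $B$ in $r$ variables, whose coefficients have norm at most $N$, where $N \geq 1$. Assume that $\|\Psi(0)\| \leq \varepsilon$ and $\|\Psi'(0) - 1\| \leq \varepsilon$ for some $\varepsilon < 1/N$. Then $\Psi$ has a unique zero $h \in B^r$ with $\|h\| \leq \varepsilon$, and the Jacobian matrix $\Psi'(h)$ is invertible.
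\end{lemma}
\begin{proof}
The map $h \mapsto h - \Psi(h)$ preserves the ball $\|h\| \leq \varepsilon$, and it is Lipschitz there with constant $N\varepsilon < 1$. So it has a unique fixed point in this ball. At this point we have $\|\Psi'(h) - 1\| \leq N\varepsilon < 1$.
\end{proof}

\subsection{Rational equations for an affinoid}

\begin{lemma}\label{lem:algebraize}
Let $B$ be a non-zero affinoid algebra, and let $t_1, \ldots, t_d \in B$ be elements whose differentials generate $\Omega_B$. Let $\Phi$ be a finite set of $\Qp$-homomorphisms $B \to \Qpb$. There exist $r \geq 1$, a tuple $y \in B^r$ and polynomials $f_1, \ldots, f_r \in \Q[T_1, \ldots, T_d, Y_1, \ldots, Y_r]$ such that:
\begin{itemize}
\item[(\textit{i})] $f(t,y) = 0$, and the matrix $(\partial f_i/\partial Y_j)(t,y)$ is invertible;
\item[(\textit{ii})] the elements of $\Phi$ take distinct values on $y$.
\end{itemize}
\end{lemma}
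\begin{proof}
Choose $x_1, \ldots, x_r \in B$, with $r \geq 1$, which define a surjection from the Tate algebra $\Qp\langle Y_1, \ldots, Y_r\rangle$ onto $B$. The elements of $\Phi$ are continuous, so they take distinct values on $x$. Choose $e$ such that the $p^et_i$ are power-bounded. We get a surjection
$$
P = \Qp\langle p^eT_1, \ldots, p^eT_d, Y_1, \ldots, Y_r\rangle \longrightarrow B, \qquad (T,Y) \longmapsto (t,x).
$$
Let $I$ be its kernel. We give $P$ the Gauss norm and $B$ the residue norm.

The conormal sequence $I/I^2 \to \Omega_P \otimes_P B \to \Omega_B \to 0$ is exact, and the $dt_i$ generate $\Omega_B$. So the map
$$
I \longrightarrow B^r, \qquad F \longmapsto \big((\partial F/\partial Y_j)(t,x)\big)_j
$$
is surjective. Choose $F_1, \ldots, F_r \in I$ which map to the standard basis, and let $N \geq 1$ be a bound for their norms. Let $0 < \varepsilon < 1/N$. As $\Q[T,Y]$ is dense in $P$, there are $f_i \in \Q[T,Y]$ with $\|f_i - F_i\| \leq \varepsilon$.

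The coefficients of $\Psi(H) = f(t, x + H)$ are the values at $(t,x)$ of the divided derivatives of the $f_i$ with respect to $Y$. They have norm at most $N$. Moreover $\|\Psi(0)\| \leq \varepsilon$ and $\|\Psi'(0) - 1\| \leq \varepsilon$. Lemma~\ref{lem:hensel} gives a tuple $y = x + h$ with $\|h\| \leq \varepsilon$ which satisfies (\textit{i}). For every $\phi \in \Phi$ we have $|\phi(y_j) - \phi(x_j)| \leq \varepsilon$. So (\textit{ii}) holds as well if $\varepsilon$ is small enough.
\end{proof}

\end{document}
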